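\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathfrak K}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Enstrophy cascade and exact laws in a channel]{Enstrophy cascade and exact third order laws for the randomly forced Navier--Stokes equations in a channel}
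\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D Navier--Stokes equations in a channel, driven by a pressure gradient, by prescribed wall stresses and by an additive white noise, all independent of the viscosity. We prove that every statistically stationary solution has a direct enstrophy cascade and obeys the corresponding exact third order law. No hypothesis is made on the solution. If the laminar profile is monotone and the noise has no shear modes, the fluctuations have enstrophy of order one while dissipating it at a fixed rate, and the law holds down to the Kraichnan scale $\nu^{1/2}$. The steady driving may also vanish with the viscosity: for noise without shear modes, weak anomalous dissipation holds if and only if its strength is much larger than $\nu^{1/2}$. As an application we obtain the Kolmogorov $4/5$ and $4/3$ laws for spanwise invariant stationary solutions of the 3D equations.
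\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The exact laws of turbulence are statements about statistically steady flows under a fixed force. In three dimensions the main one is the Kolmogorov $4/5$ law, which expresses a constant flux of energy towards small scales \cite{Fr95}. In two dimensions enstrophy takes the place of energy, which instead moves to large scales \cite{Kr67,Ey96}.

The rigorous results for the Navier--Stokes equations are of two kinds. In \cite{BDL23,BCCDLS24,Ch23,CP25}, special solutions with anomalous dissipation are constructed together with forces that depend on the viscosity $\nu$. Hofmanov\'a, Pappalettera, Zhu and Zhu \cite{HPZZ} proved an $L^p$-in-time $4/5$ law for the solutions of \cite{BCCDLS24}. The works \cite{BCZPSW19,BCZPSW20} treat stationary solutions under a fixed white noise, but they are conditional. They derive the flux laws from \emph{weak anomalous dissipation}, which means that $\nu\E\|u\|_{L^2}^2\to0$ in 3D and that $\nu\E\|\omega\|_{L^2}^2\to0$ for the vorticity in 2D. The analogous property is known for passive scalars \cite{BCZGH16,BBPS22}. Its validity for the Navier--Stokes equations is left open in these papers. A further obstacle, raised in \cite{HPZZ}, is that one may not know which stationary solution to select.

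In this paper we prove weak anomalous dissipation and the flux law for \emph{every} stationary solution of a Navier--Stokes system with fixed forcing. Let $\T=\R/2\pi\mathbb Z$ and $D=\T\times(0,\pi)$, with coordinates $(x,y)$. We study
\begin{equation}\label{eq:NS}
\begin{aligned}
\dif u+(u\cdot\nabla u+\nabla p)\dif t&=\nu\Delta u\,\dif t-\vartheta b\,\mathbf e_1\dif t+\dif\Xi,\qquad \div u=0,\\
u_2=0,\qquad \nu\p_yu_1&=\vartheta\tau(y)\qquad\text{for }y\in\{0,\pi\},
\end{aligned}
\end{equation}
where $\tau(y)=\tau_0+by$. Thus a constant pressure gradient is balanced by prescribed shear stresses on the walls. The parameter $\vartheta$ is the strength of this steady driving. The main case is $\vartheta=1$, in which no datum depends on $\nu$. The mean of $u_1$ is conserved and we take it to be zero. Without noise, \eqref{eq:NS} has the laminar Couette--Poiseuille solution $U(y)\mathbf e_1$, with
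$$
U'=\frac{\vartheta}{\nu}\tau,\qquad \beta:=U''=\frac{\vartheta b}{\nu}.
$$

All spatial integrals are normalized to be averages, and $\|\cdot\|$, $\la\cdot,\cdot\ra$ refer to $L^2(D)$. Let $(e_k)$ be the Dirichlet eigenbasis formed by the \emph{shear modes} $\sqrt2\sin jy$ and by $2\cos mx\sin jy$, $2\sin mx\sin jy$, where $j,m\ge1$. Its eigenvalues are denoted by $\lambda_k$. Write $u=U\mathbf e_1+v$ and $w=\p_yv_1-\p_xv_2$. The noise $\Xi$ is the divergence-free field of mean zero, tangent to the walls, whose vorticity is $\sum_k\sigma_ke_kW_k$, with independent Brownian motions $W_k$. Then \eqref{eq:NS} is equivalent to
\begin{equation}\label{eq:w}
\dif w+(U\p_xw+\beta v_2+v\cdot\nabla w)\dif t=\nu\Delta w\,\dif t+\sum_k\sigma_ke_k\dif W_k,
\end{equation}
where $v=(\p_y\psi,-\p_x\psi)$, $\Delta\psi=w$, and $\psi=w=0$ on the walls. Our only assumption concerns the data.

\smallskip
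(\textbf H) We have $b\ne0$, $0<\sum_k\lambda_k\sigma_k^2<\infty$, $\nu\in(0,1]$ and $\vartheta\in[0,1]$.
\smallskip

The enstrophy input is $\eta=\frac12\sum_k\sigma_k^2=\eta_0+\eta_*$, where $\eta_0$ is the contribution of the shear modes. If only shear modes are forced, \eqref{eq:w} has a solution that solves the heat equation, so this part of the input should not be expected to cascade. We therefore let $z=z(t,y)$ be the stationary solution of the heat equation driven by the shear modes of the noise. In particular, $z=0$ when $\eta_0=0$. Finally, set
$$
\kappa:=\min\{1,\sqrt\nu/\vartheta\},
$$
so that $\kappa=\sqrt\nu$ for fixed forcing. Constants depend only on $\tau$ and on the noise coefficients. Our main result is established in Theorem~\ref{th:bounds}.

\begin{theorem}\label{th:main}
Assume {\em(\textbf H)}. Every stationary solution of \eqref{eq:w} satisfies
$$
\nu\E\|\nabla w\|^2=\eta,\qquad \nu\E\|w-z\|^2\le C\kappa^{1/3}.
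$$
If $\eta_0=0$, then $\nu\E\|w\|^2\to0$ as $\nu\to0$ if and only if $\vartheta/\sqrt\nu\to\infty$. If moreover $\tau$ has no zero in $[0,\pi]$, then $c\kappa^2\le\nu\E\|w\|^2\le C\kappa^2$. In that case, for $\vartheta=1$ and all $\nu\in(0,1]$,
$$
c\le\E\|w\|^2\le C,\qquad \nu\E\|\nabla w\|^2=\eta .
$$
\end{theorem}

The last line is the two-dimensional zeroth law for the fluctuations. It is produced by the nonlinear term: for the Stokes equations with the same forcing, $\E\|w\|^2$ is of order $1/\nu$.

To state the flux law, extend $u_1$ evenly and $u_2,w$ oddly across the walls, which gives functions on $\T^2$. With $\delta_hf=f(\cdot+h)-f$, define
$$
\mathcal Y^\nu(\ell):=\frac1{2\pi}\E\int_{\mathbb S^1}\int_{\T^2}(\delta_{\ell\hat n}u\cdot\hat n)\,|\delta_{\ell\hat n}w|^2\,\dif S(\hat n).
$$
Let $\eps_*$ be the energy input of the modes that are not shear modes, that is, the sum of $\sigma_k^2/(2\lambda_k)$ over these modes. The next result follows from Theorem~\ref{th:yaglom}.

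\begin{theorem}\label{th:main2}
Assume {\em(\textbf H)} and $\vartheta/\sqrt\nu\to\infty$. Let $\ell_D=\kappa^K$ with $0<K<1/6$. For every family of stationary solutions,
$$
\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{\ell\in[\ell_D,\ell_I]}\left|\frac{\mathcal Y^\nu(\ell)}{\ell}+2\eta_*\right|=0,
\qquad
\lim_{\nu\to0}\E\int_DU'v_1v_2=\eps_* .
$$
If $\eta_0=0$ and $\tau$ has no zero in $[0,\pi]$, any $K\in(0,1)$ is admissible.
\end{theorem}

Thus both halves of Kraichnan's picture hold. In the limit, all the enstrophy injected into $x$-dependent modes goes to small scales, and all the energy injected into them is handed to the laminar flow. For $\vartheta=1$ the last statement gives $\ell_D=\nu^{1/2-}$, the dissipation scale predicted in \cite{Kr67}.

We now add a periodic spanwise direction $x_3$ and a third component $u_3=\theta$, with $\p_y\theta=0$ on the walls. It is forced by $\sum_k\gamma_kg_k\dif B_k$. Here $g_k$ runs over the normalized Neumann eigenfunctions of $D$ that depend on $x$, with eigenvalues $\mu_k$ and $\sum_k\mu_k\gamma_k^2<\infty$. The Brownian motions $B_k$ are independent of each other and of $(w,W)$. Each stationary solution of \eqref{eq:w} then determines a stationary solution $\mathbf u=(u,\theta)$ of the 3D Navier--Stokes equations which does not depend on $x_3$, see Section~\ref{s:4}. Extend $\theta$ evenly and put $\eps=\frac12\sum_k\gamma_k^2$ and
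\begin{align*}
S_\|^\nu(\ell)&:=\frac1{4\pi}\E\int_{\mathbb S^2}\int_{\T^3}(\delta_{\ell\hat n}\mathbf u\cdot\hat n)^3\,\dif S(\hat n),\\
S_0^\nu(\ell)&:=\frac1{4\pi}\E\int_{\mathbb S^2}\int_{\T^3}|\delta_{\ell\hat n}\mathbf u|^2\,\delta_{\ell\hat n}\mathbf u\cdot\hat n\,\dif S(\hat n).
\end{align*}
Theorem~\ref{th:45} gives the following.

\begin{theorem}\label{th:main3}
Assume {\em(\textbf H)} and $\vartheta/\sqrt\nu\to\infty$. Let $\ell_D=\kappa^K$ with $0<K<1/12$. For every family of such solutions,
$$
\lim_{\ell_I\to0}\limsup_{\nu\to0}\sup_{\ell\in[\ell_D,\ell_I]}\left(\left|\frac{S_\|^\nu(\ell)}{\ell}+\frac45\eps\right|+\left|\frac{S_0^\nu(\ell)}{\ell}+\frac43\eps\right|\right)=0.
$$
\end{theorem}

The proof of Theorem~\ref{th:main} is not perturbative. The a priori size of the fluctuations relative to the laminar flow is $\kappa$, which may tend to zero arbitrarily slowly. Nonlinear enhanced dissipation results such as \cite{CZEW20,MZ20} need perturbations smaller than a power of the Reynolds number, so they do not apply. We use three identities, all valid at any amplitude.

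First, since $U''$ is constant, $\|w\|^2$ is conserved by the inviscid dynamics. This is the classical stability mechanism of Arnold type \cite{Ar65}. Second, a positive commutator bounds the $x$-dependent part of $w$. The multiplier is a variant of the cross term in the hypocoercive functionals of \cite{BW13,BCZ17,CZEW20}. Third, we must show that the injected enstrophy is not simply deposited in the $x$-average of $w$, on which the shear has no effect. A direct estimate of the Reynolds stress is far too weak for this. We replace the Fourier coefficients of the $x$-average by Casimirs of the total vorticity, which satisfy the exact equation \eqref{eq:Y} with no transport term. The use of Casimirs to describe mean flows comes from geophysical fluid dynamics \cite{KM85,Na96}, and their It\^o balances appear in \cite{KP05}. What is new is that these identities close into a bound that is uniform in $\nu$. The resulting picture agrees with the formal quasilinear theory of \cite{BNT13,LBFKL14}. The passage from the bounds to the flux laws follows \cite{BCZPSW19,BCZPSW20,HPZZ}.

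\begin{remark}
We list what is not proved.

(i) The problem of \cite{BCZPSW19}, with white noise alone on $\T^3$, remains open. Theorem~\ref{th:main3} concerns only solutions that do not depend on $x_3$.

(ii) The laminar flow is large: it has amplitude $\vartheta/\nu$ and dissipates at a rate of order $\vartheta^2/\nu$. Our statements about dissipation refer to the fluctuations around it. Some sink of energy is unavoidable, since $\nu\E\|w\|^2$ equals the energy input when $\vartheta=0$. Theorem~\ref{th:main} determines how weak the steady driving can be.

(iii) The laws are averaged in space and use the reflected fields. We do not determine how the dissipation is distributed across the channel.
\end{remark}

\section{Anomalous dissipation of enstrophy}\label{s:2}

\begin{definition}
A stationary solution of \eqref{eq: w} is an adapted process $w$ with paths in $C(\R;L^2)\cap L^2_{\rm loc}(\R;H^1_0)$ which satisfies the equation weakly and is stationary jointly with the increments of the $W_k$.
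\end{definition}

The linear operator $w\mapsto U\p_xw+\beta v_2$ is skew-symmetric in $L^2$ and bounded from $H^1_0$ to $L^2$. Hence, for fixed $\nu$, the standard theory \cite[Chapter 2]{KS12} applies without change. The equation is globally well posed in $L^2$ and Feller, and stationary solutions exist. They have paths in $C(\R;H_0^1)\cap L^2_{\rm loc}(\R;H^2)$, with $\E\|w\|^p<\infty$ for all $p$ and $\E\|\Delta w\|^2<\infty$. Together with \eqref{eq:mom} below, this justifies the uses of It\^o's formula that follow.

By the reflection $x\mapsto-x$ we may assume $b>0$. If $\tau$ has no zero, the reflection $y\mapsto\pi-y$ allows us to assume $\tau_0>0$ as well. We write $\bar f$ for the $x$-average of $f$, and
$$
\tilde f=f-\bar f,\qquad [f]=\frac{\bar f(\pi)-\bar f(0)}\pi=\int_D\p_yf .
$$
The operator $\p_x^{-1}$ acts on functions with zero $x$-average. We often use the one-dimensional Sobolev inequalities
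\begin{equation}\label{eq:sob}
\|f\|_{L^\infty_yL^2_x}\lesssim\|f\|_{H^1},\qquad\|\p_x^{-1}\tilde f\|_{L^2_yL^\infty_x}\lesssim\|f\| .
\end{equation}
Throughout, $w$ is a stationary solution and
$$
M:=(1+\|w\|^2+\|z\|^2)^{1/2},\qquad \m:=(\E M^2)^{1/2}.
$$

\begin{lemma}\label{lem:apriori}
We have $\nu\E\|\nabla w\|^2=\eta$ and, for every $p\ge0$,
\begin{equation}\label{eq:mom}
\nu\E\big[M^p\|\nabla w\|^2\big]\le C_p\E M^p,\qquad \E M^p\le C_p\nu^{-p/2}.
\end{equation}
Moreover,
\begin{gather}
\E\|\Delta w\|^2\lesssim\nu^{-3}\m^2,\label{eq:H2}\\
\sum_k\frac{\sigma_k^2}{2\lambda_k}-\nu\E\|w\|^2=\E\int_DU'v_1v_2=\vartheta\la\tau,\E w\ra.\label{eq:energy}
\end{gather}
\end{lemma}

\begin{proof}
The three transport terms in \eqref{eq:w} are orthogonal to $w$. This gives the first claim, and also
$$
\dif M^2=2\big(\eta+\eta_0-\nu\|\nabla w\|^2-\nu\|\nabla z\|^2\big)\dif t+\dif N,
$$
where $N$ is a martingale whose quadratic variation grows at rate at most $CM^2$. It\^o's formula for $M^{p+2}$ and stationarity give $\nu\E[M^p(\|\nabla w\|^2+\|\nabla z\|^2)]\le C_p\E M^p$. The Poincar\'e inequality and induction on $p$ yield \eqref{eq:mom}.

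Since $w=\p_xw=v_2=0$ on the walls, integration by parts gives
$$
\la\Delta w,U\p_xw\ra=-\int_DU'\p_xw\,\p_yw,\qquad\la\Delta w,v_2\ra=0,
$$
$$
|\la\Delta w,v\cdot\nabla w\ra|\le\|\nabla v\|\|\nabla w\|_{L^4}^2\lesssim\|w\|\|\nabla w\|\|\Delta w\|.
$$
It\^o's formula for $\|\nabla w\|^2$, Young's inequality and \eqref{eq:mom} with $p=2$ then imply
$$
\nu\E\|\Delta w\|^2\lesssim1+\nu^{-1}\E\|\nabla w\|^2+\nu^{-1}\E\big[\|w\|^2\|\nabla w\|^2\big]\lesssim\nu^{-2}\m^2 .
$$

The first equality in \eqref{eq:energy} is It\^o's formula for $\|v\|^2=-\la w,\psi\ra$. For the second, average \eqref{eq:w} in $x$ and use $\overline{v_2w}=\p_y\overline{v_1v_2}$. This shows that $\E\,\overline{v_1v_2}-\nu\E\bar w$ is affine in $y$. It vanishes on both walls, so it is zero.
\end{proof}

We next estimate the $x$-dependent part of the vorticity.

\begin{proposition}\label{prop:comm}
Let $\vartheta>0$. Then $\E\|\tilde\psi\|^2\lesssim\m/\vartheta$. If $\tau$ has no zero in $[0,\pi]$, then $\E\|\tilde w\|^2\lesssim\m/\vartheta$.
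\end{proposition}

\begin{proof}
For an affine function $g(y)$ set
\begin{equation}\label{eq:G}
\mathcal D:=g\p_y+\tfrac12g',\qquad G(w):=\la\p_x^{-1}\tilde w,\mathcal D\tilde w\ra .
\end{equation}
The operators $\p_x^{-1}$ and $\mathcal D$ commute and are skew-symmetric on $H^1_0$. Hence the derivative of $G$ in the direction $h$ is $2\la\p_x^{-1}\tilde h,\mathcal D\tilde w\ra$. Also $G(e_k)=0$ for all $k$, so there is no It\^o correction. As $v_2=-\p_x\psi$, the two linear transport terms in \eqref{eq:w} contribute to the drift of $G$ the quantity
\begin{equation}\label{eq:B}
\mathcal B_g:=-2\la U\tilde w-\beta\tilde\psi,\mathcal D\tilde w\ra
=\int_DgU'\tilde w^2-\beta\big[g(\p_y\tilde\psi)^2\big]+2\beta\int_Dg'(\p_y\tilde\psi)^2 .
\end{equation}
Here we used $2\la\mathcal D\tilde\psi,\Delta\tilde\psi\ra=[g(\p_y\tilde\psi)^2]-2\int_Dg'(\p_y\tilde\psi)^2$. By \eqref{eq:sob},
\begin{equation}\label{eq:nonlin}
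|\la v\cdot\nabla w,\p_x^{-1}\mathcal D\tilde w\ra|\le\|v\|_{L^\infty_yL^2_x}\|\nabla w\|\|\p_x^{-1}\mathcal D\tilde w\|_{L^2_yL^\infty_x}\lesssim\|w\|\|\nabla w\|^2 .
\end{equation}
Stationarity, \eqref{eq:mom} with $p=1$ and \eqref{eq:H2} now give, for $g=\tau$ and for $g=1$,
\begin{equation}\label{eq:EB}
\E\mathcal B_g\lesssim\E\big[M\|\nabla w\|^2\big]+\nu\big(\E\|\nabla w\|^2\big)^{1/2}\big(\E\|\Delta w\|^2\big)^{1/2}\lesssim\m/\nu .
\end{equation}

It remains to bound $\mathcal B_g$ from below. We have
$$
2\int_D\tau\tilde w\,\p_y\tilde\psi=\big[\tau(\p_y\tilde\psi)^2\big]-b\|\p_y\tilde\psi\|^2+b\|\p_x\tilde\psi\|^2 .
$$
Inserting this in \eqref{eq:B} with $g=\tau$, we obtain a sum of squares:
$$
\mathcal B_\tau=\frac\vartheta\nu\Big(\|\tau\tilde w-b\,\p_y\tilde\psi\|^2+b^2\|\p_x\tilde\psi\|^2\Big)\ge\frac{\vartheta b^2}\nu\|\tilde\psi\|^2 .
$$
Together with \eqref{eq:EB} this proves the first claim.

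Now let $\tau_0>0$, so that $U'\ge\beta y$. The Fourier coefficients in $x$ of index $m\ne0$ satisfy
$$
\p_y\hat\psi_m(\pi)=\int_0^\pi\frac{\sinh my}{\sinh m\pi}\,\hat w_m(y)\,\dif y,\qquad0\le\frac{\sinh my}{\sinh m\pi}\le\frac y\pi .
$$
By the Cauchy--Schwarz inequality,
$$
|\p_y\hat\psi_m(\pi)|^2\le\int_0^\pi\frac{y^2}{\pi^2\beta y}\,\dif y\int_0^\pi U'|\hat w_m|^2\dif y=\frac1{2\beta}\int_0^\pi U'|\hat w_m|^2\dif y .
$$
The boundary term in \eqref{eq:B} at $y=0$ has a favorable sign. Therefore
$$
\mathcal B_1\ge\frac12\int_DU'\tilde w^2\ge\frac{\vartheta\tau_0}{2\nu}\|\tilde w\|^2,
$$
and \eqref{eq:EB} gives the second claim.
\end{proof}

The following estimate for the $x$-average is where the pressure gradient, that is $b\neq0$, is needed.

\begin{proposition}\label{prop:mean}
Let $\vartheta>0$. Then $\E\|\bar w-z\|^2\lesssim\m/\vartheta$ and $\|\E\bar w\|\lesssim1/\vartheta$.
\end{proposition}

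\begin{proof}
The function $\xi:=y+w/\beta$ is an affine function of the total vorticity $U'+w$. It satisfies
$$
\dif\xi+u\cdot\nabla\xi\,\dif t=\nu\Delta\xi\,\dif t+\beta^{-1}\sum_k\sigma_ke_k\dif W_k,\qquad\xi=y\ \text{ on the walls}.
$$
For $s\in\R$ let $\varphi_j(s)=\sqrt2\sin js$ and $\Phi_j(s)=-\sqrt2j^{-1}\cos js$, so that $\Phi_j'=\varphi_j$ and $\varphi_j'=-j^2\Phi_j$. Define
$$
Y_j:=\beta\int_D\Phi_j(\xi),\qquad w_j:=\la w,\varphi_j(y)\ra,\qquad z_j:=\la z,\varphi_j(y)\ra .
$$
We identify $\bar w$ and $z$ with the sequences $(w_j)$ and $(z_j)$ in $\ell^2$, and write $Y=(Y_j)$.

We first show that
\begin{equation}\label{eq:Yw}
\|Y\|_{\ell^2}\lesssim\|w\|,\qquad\|Y-\bar w\|_{\ell^2}\lesssim\beta^{-1}\|\nabla w\|^2 .
\end{equation}
Take a finitely supported sequence $(a_j)$ of unit norm in $\ell^2$, and set $\varphi=\sum a_j\varphi_j$, $\Phi=\sum a_j\Phi_j$. Let $\varphi^*$ be the Hardy--Littlewood maximal function of the periodic function $\varphi$. Then $\|\varphi^*(y)\|\lesssim1$ and
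$$
|\Phi(\xi)-\Phi(y)|\le2\beta^{-1}|w|\varphi^*(y).
$$
Since $\int_D\Phi(y)=0$, we get $|\sum a_jY_j|\le2\int_D|w|\varphi^*\lesssim\|w\|$. This is the first bound. Next, $\Phi$ has a primitive that vanishes at $0$ and $\pi$, so $\int_D\Phi(\xi)\p_y\xi=0$. This means $\sum a_jY_j=-\int_D\Phi(\xi)\p_yw$. On the other hand, $\sum a_jw_j=-\int_D\Phi(y)\p_yw$. Therefore
$$
\Big|\sum_ja_j(Y_j-w_j)\Big|\le\frac2\beta\int_D|\p_yw||w|\varphi^*\lesssim\frac1\beta\|\p_yw\|\|w\|_{L^\infty_yL^2_x},
$$
and \eqref{eq:sob} gives the second bound in \eqref{eq:Yw}.

We now apply It\^o's formula to $Y_j$. The transport term integrates to zero. Since $\varphi_j(\xi)=0$ on the walls, the viscous term equals $-\nu\beta\int_D\varphi_j'(\xi)|\nabla\xi|^2$. Observe that
$$
|\nabla\xi|^2=2\p_y\xi-1+\beta^{-2}|\nabla w|^2,\qquad\int_D\varphi_j'(\xi)\p_y\xi=0,\qquad\beta\int_D\varphi_j'(\xi)=-j^2Y_j .
$$
With $q:=\frac12\sum_k\sigma_k^2e_k^2$, which has average $\eta$, we arrive at
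\begin{equation}\label{eq:Y}
\dif Y_j=(-\nu j^2Y_j+r_j)\dif t+\sum_k\sigma_k\la\varphi_j(\xi),e_k\ra\dif W_k,\qquad r_j:=\frac1\beta\int_D\varphi_j'(\xi)\big(q-\nu|\nabla w|^2\big).
\end{equation}
Note that $|r_j|\le\sqrt2j\beta^{-1}(\eta+\nu\|\nabla w\|^2)$.

The process $z_j$ solves the same equation with $r_j=0$ and with $y$ in place of $\xi$. Hence the quadratic variation of $Z_j:=Y_j-z_j$ grows at rate at most
$$
2\eta\|\varphi_j(\xi)-\varphi_j(y)\|^2\lesssim\min\{1,j^2\beta^{-2}\|w\|^2\}.
$$
We apply It\^o's formula to $j^{-2}Z_j^2$, take expectations and sum over $j$. Since $\sum_jj^{-2}\min\{1,j^2r^2\}\lesssim r$ for $r>0$, and $\sum_j|Z_j|/j\lesssim\|Z\|_{\ell^2}\lesssim M$ by \eqref{eq:Yw}, this gives
$$
\nu\E\|Z\|_{\ell^2}^2\lesssim\beta^{-1}\E\big[M(1+\nu\|\nabla w\|^2)\big]+\beta^{-1}\E\|w\|\lesssim\beta^{-1}\m .
$$
Multiplying the two bounds for $Y-\bar w$ that follow from \eqref{eq:Yw}, we also have
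$$
\E\|Y-\bar w\|_{\ell^2}^2\lesssim\beta^{-1}\E\big[\|w\|\|\nabla w\|^2\big]\lesssim(\beta\nu)^{-1}\m .
$$
As $\beta\nu=\vartheta b$, the first claim follows.

Finally, \eqref{eq:Y} gives $|\E Y_j|=|\E r_j|/(\nu j^2)\lesssim1/(\vartheta j)$, and \eqref{eq:Yw} gives $\|\E(Y-\bar w)\|_{\ell^2}\lesssim1/\vartheta$. This proves the second claim.
\end{proof}

Both propositions bound a quantity quadratic in $w$ by the first power of $\m$. This allows us to close the estimate.

\begin{theorem}\label{th:bounds}
Assume {\em(\textbf H)} and let $w$ be a stationary solution.
\begin{enumerate}
\item[(i)] $\nu\E\|w-z\|^2\lesssim\kappa^{1/3}$.
\item[(ii)] If $\tau$ has no zero in $[0,\pi]$, then $\nu\E\|w-z\|^2\lesssim\kappa^2+\kappa\sqrt{\eta_0}$.
\item[(iii)] If $\eta_0=0$, then $\nu\E\|w\|^2\gtrsim\kappa^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\kappa=1$, then (i) and (ii) follow from \eqref{eq:mom}. So let $\kappa=\sqrt\nu/\vartheta<1$. By \eqref{eq:mom} we have $\nu\m/\vartheta\lesssim\kappa$. Interpolation and Proposition~\ref{prop:comm} give
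$$
\nu\E\|\tilde w\|^2\le\big(\nu\E\|\tilde\psi\|^2\big)^{1/3}\big(\nu\E\|\nabla w\|^2\big)^{2/3}\lesssim\kappa^{1/3},
$$
while Proposition~\ref{prop:mean} gives $\nu\E\|\bar w-z\|^2\lesssim\kappa$. This proves (i).

If $\tau$ has no zero, the two propositions give $\E\|w-z\|^2\lesssim\m/\vartheta$. Since $\E\|z\|^2\le\eta_0/\nu$,
$$
\m^2\le1+2\E\|w-z\|^2+3\E\|z\|^2\lesssim\m/\vartheta+\eta_0/\nu .
$$
Hence $\m\lesssim1/\vartheta+\sqrt{\eta_0/\nu}$, and (ii) follows.

For (iii), note that $\eps_*>0$ and that \eqref{eq:energy} implies
$$
\eps_*\le\nu\E\|w\|^2+\vartheta\|\tau\|(\E\|w\|^2)^{1/2}.
$$
One of the two terms on the right is at least $\eps_*/2$. In either case $\nu\E\|w\|^2\gtrsim\kappa^2$.
\end{proof}

Theorem~\ref{th:main} follows from Lemma~\ref{lem:apriori} and Theorem~\ref{th:bounds}. Since no stationary solution is excluded, we also control long-time averages for arbitrary initial data.

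\begin{corollary}
Assume {\em(\textbf H)}, $\vartheta=1$, $\eta_0=0$, and that $\tau$ has no zero in $[0,\pi]$. For every $\nu\in(0,1]$ and every deterministic initial datum in $L^2$, the solution of \eqref{eq:w} satisfies
$$
\limsup_{T\to\infty}\frac1T\int_0^T\E\|w\|^2\dif t\le C,\qquad\lim_{T\to\infty}\frac\nu T\int_0^T\E\|\nabla w\|^2\dif t=\eta,
$$
where $C$ depends neither on $\nu$ nor on the datum.
\end{corollary}

\begin{proof}
It\^o's formula for $\|w\|^2$ and $\|w\|^4$ gives the second statement and $\sup_t\E\|w(t)\|^4<\infty$. So the time-averaged laws are tight in $L^2$, and $\|w\|^2$ is uniformly integrable with respect to them. Their limit points are invariant measures by the Feller property, and Theorem~\ref{th:bounds}(ii) applies to each of them.
\end{proof}

\section{Flux law for the enstrophy}\label{s:3}

We use the kinematic part of the K\'arm\'an--Howarth--Monin relation in Fourier variables. It is classical \cite{Fr95}, and we recall the derivation. Let $J_n$ and $\mathsf j_n$ be the ordinary and the spherical Bessel functions, and put
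$$
\rho(s)=\frac{2J_1(s)}s,\qquad\rho_0(s)=\frac{3\mathsf j_1(s)}s,\qquad\rho_\|(s)=\frac{15\mathsf j_2(s)}{s^2}.
$$
Each of these functions differs from $1$ by at most $C\min\{1,s^2\}$. Moreover $s\rho(s)$, $s^2\rho_0(s)$ and $s^2\rho_\|(s)$ are bounded. Write $\Lambda=\sqrt{-\Delta}$.

\begin{proposition}\label{prop:khm}
Let $u\in H^1\cap L^\infty(\T^d)$ be divergence-free, and let $\mathsf A$ denote the average over $\hat n\in\mathbb S^{d-1}$ and over $\T^d$. If $d=2$ and $f\in H^1(\T^2)$, then
\begin{equation}\label{eq:khm2}
\mathsf A\big[(\delta_{\ell\hat n}u\cdot\hat n)|\delta_{\ell\hat n}f|^2\big]=-2\ell\,\la u\cdot\nabla f,\rho(\ell\Lambda)f\ra .
\end{equation}
If $d=3$, then
\begin{equation}\label{eq:khm3}
\begin{aligned}
s_0(\ell):=\mathsf A\big[(\delta_{\ell\hat n}u\cdot\hat n)|\delta_{\ell\hat n}u|^2\big]&=-\tfrac43\ell\,\la u\cdot\nabla u,\rho_0(\ell\Lambda)u\ra,\\
s_\|(\ell):=\mathsf A\big[(\delta_{\ell\hat n}u\cdot\hat n)^3\big]&=-\tfrac45\ell\,\la u\cdot\nabla u,\rho_\|(\ell\Lambda)u\ra .
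\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
By density we may assume that all functions are smooth. Expanding the increments and using $\div u=0$, we find
\begin{equation}\label{eq:div}
\div_h\int_{\T^d}\delta_hu\,\delta_hf\,\delta_hg=-2\sum_{k\in\mathbb Z^d}\operatorname{Re}\Big(\widehat{u\cdot\nabla f}(k)\overline{\hat g(k)}+\widehat{u\cdot\nabla g}(k)\overline{\hat f(k)}\Big)\cos(k\cdot h).
\end{equation}
Integrating over the ball $|h|\le\ell$ with $f=g$ gives \eqref{eq:khm2} and the formula for $s_0$.

For $s_\|$, take $f=u_i$ and $g=u_j$ in \eqref{eq:div}, multiply by $\hat n_i\hat n_j$, sum over $i,j$ and average over the sphere $h=\ell\hat n$. The left hand side becomes $\ell^{-4}(\ell^4s_\|)'-2s_0/\ell$. With $s=\ell|k|$, the average of $\hat n_i\hat n_j\cos(\ell k\cdot\hat n)$ is $\delta_{ij}\mathsf j_1(s)/s-\mathsf j_2(s)k_ik_j/|k|^2$. The second term does not contribute because $k\cdot\hat u(k)=0$. Hence the right hand side equals $s_0/\ell$, and $(\ell^4s_\|)'=3\ell^3s_0$. We conclude by $\int_0^st^3\mathsf j_1(t)\dif t=s^3\mathsf j_2(s)$.
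\end{proof}

\begin{theorem}\label{th:yaglom}
Assume {\em(\textbf H)}, let $w$ be a stationary solution and set $R:=(\nu\E\|w-z\|^2)^{1/2}$. Then for all $\ell>0$
$$
\left|\frac{\mathcal Y^\nu(\ell)}\ell+2\eta_*\right|\lesssim\ell^2+\frac R\ell,\qquad\left|\E\int_DU'v_1v_2-\eps_*\right|\lesssim R .
$$
\end{theorem}

\begin{proof}
The reflected velocity $u$ is divergence-free and belongs to $H^1\cap L^\infty(\T^2)$. The odd extension of $w$ belongs to $H^1(\T^2)$. On odd functions, $\Lambda^2$ acts as the Dirichlet Laplacian of $D$. Put $\rho_k=\rho(\ell\sqrt{\lambda_k})$, $w_k=\la w,e_k\ra$ and $z_k=\la z,e_k\ra$.

Since $v_2=-\p_x\Delta^{-1}w$, we have $\la v_2,\rho(\ell\Lambda)w\ra=0$. So \eqref{eq:khm2} and It\^o's formula for $w_k^2$ give
$$
-\frac{\mathcal Y^\nu(\ell)}{2\ell}=\E\la u\cdot\nabla w+\beta v_2,\rho(\ell\Lambda)w\ra=\sum_k\rho_k\Big(\frac{\sigma_k^2}2-\nu\lambda_k\E w_k^2\Big).
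$$
For shear modes $\nu\lambda_k\E z_k^2=\sigma_k^2/2$, and for the other modes $z_k=0$. Hence the last sum equals
$$
\eta_*+O\Big(\ell^2\sum_k\lambda_k\sigma_k^2\Big)-\nu\sum_k\rho_k\lambda_k\E\big(w_k^2-z_k^2\big).
$$
As $|\rho_k|\lambda_k\lesssim\sqrt{\lambda_k}/\ell$, the last term is bounded by
$$
C\nu\ell^{-1}\E\big[\|\nabla(w+z)\|\|w-z\|\big]\lesssim R/\ell .
$$
This proves the first estimate. By \eqref{eq:energy}, $\E\int_DU'v_1v_2-\eps_*=\nu\E(\|z\|^2-\|w\|^2)$, which is $O(R)$ as well.
\end{proof}

By Theorem~\ref{th:bounds} we have $R\lesssim\kappa^{1/6}$ in general, and $R\lesssim\kappa$ if $\eta_0=0$ and $\tau$ has no zero. Theorem~\ref{th:main2} follows.

\section{Kolmogorov $4/5$ and $4/3$ law}\label{s:4}

In this section $\kappa=\sqrt\nu/\vartheta<1$. For solutions independent of $x_3$, the third component of the 3D system reads
\begin{equation}\label{eq:theta}
\dif\theta+u\cdot\nabla\theta\,\dif t=\nu\Delta\theta\,\dif t+\sum_k\gamma_kg_k\dif B_k,\qquad\p_y\theta=0\ \text{ on the walls}.
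\end{equation}
Let $\mathcal S(t,s)$ be the solution operator of \eqref{eq:theta} without noise. On functions of mean zero it has norm at most $e^{-\nu(t-s)}$. Thus the stationary solution of mean zero is
\begin{equation}\label{eq:rep}
\theta(t)=\sum_k\gamma_k\int_{-\infty}^t\mathcal S(t,s)g_k\,\dif B_k(s),
\end{equation}
and it satisfies $\nu\E\|\nabla\theta\|^2=\eps$. Define
$$
\K:=1+\sup_{t\in\R}\sqrt\nu\,e^{-\nu|t|/4}\|w(t)\| .
$$
It\^o's formula for $\|w\|^2$ and Doob's inequality give $\nu\E\sup_I\|w\|^2\lesssim1$ on every interval $I$ of length $1/\nu$. Summing over such intervals, we obtain $\E\K^2\lesssim1$.

\begin{lemma}\label{lem:scalar}
Let $f_0\in H^1$ have mean zero. Let $f$ solve $\p_tf\pm u(\pm t)\cdot\nabla f=\nu\Delta f$ for $t\ge0$, with Neumann conditions and $f(0)=f_0$. Then, almost surely,
$$
\nu\int_0^\infty\|\tilde f\|^2\dif t\lesssim\K\,\kappa^{1/4}F_0,\qquad F_0:=\|f_0\|^2+\nu^3\|\nabla f_0\|^2 .
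$$
\end{lemma}

\begin{proof}
The energy identity and the Poincar\'e inequality give $\nu\int_0^\infty e^{\nu t}\|\nabla f\|^2\dif t\le F_0$. As in the proof of \eqref{eq:H2},
$$
\frac{\dif}{\dif t}\|\nabla f\|^2+\nu\|\Delta f\|^2\lesssim\nu^{-1}\big(1+\|w(\pm t)\|^2\big)\|\nabla f\|^2 .
$$
Therefore $\int_0^\infty\|\Delta f\|^2\dif t\lesssim\K^2\nu^{-4}F_0$.

Consider $G(f)$ from \eqref{eq:G}, now with $g=\tau\sin y$. This function vanishes on the walls, so $\mathcal D$ is skew-symmetric on $H^1$. The shear contributes $\pm\frac\vartheta\nu\int_Dh\tilde f^2$ to the time derivative of $G(f)$, where $h=\tau^2\sin y$. The other terms are estimated as in \eqref{eq:nonlin} and \eqref{eq:EB}. Since $G(f(t))\to0$ along a sequence of times tending to infinity,
$$
\frac\vartheta\nu\int_0^\infty\!\!\int_Dh\tilde f^2\,\dif t\lesssim\|f_0\|\|\nabla f_0\|+\int_0^\infty\big(\|w(\pm t)\|\|\nabla f\|^2+\nu\|\nabla f\|\|\Delta f\|\big)\dif t\lesssim\K\nu^{-3/2}F_0 .
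$$
The zeros of $h$ have order at most three, so the set $\{y:h(y)<r^3\}$ has measure $O(r)$. Splitting $D$ accordingly and using \eqref{eq:sob}, we get
$$
\nu\int_0^\infty\|\tilde f\|^2\dif t\lesssim r^{-3}\K\kappa F_0+r\nu\int_0^\infty\|\nabla f\|^2\dif t\lesssim(r^{-3}\kappa+r)\K F_0 .
$$
Choose $r=\kappa^{1/4}$.
\end{proof}

\begin{proposition}\label{prop:theta}
We have $\nu\E\|\theta\|^2\lesssim\kappa^{1/6}$.
\end{proposition}

\begin{proof}
We condition on $w$ and apply the It\^o isometry to \eqref{eq:rep}. By stationarity of $w$ and Lemma~\ref{lem:scalar} with the plus sign,
$$
\nu\E\|\tilde\theta\|^2=\nu\sum_k\gamma_k^2\,\E\int_0^\infty\big\|\widetilde{\mathcal S(t,0)g_k}\big\|^2\dif t\lesssim\kappa^{1/4}.
$$
For the $x$-average we use duality. Let $\chi_j=\sqrt2\cos jy$. Then $f_j(t)=\mathcal S(0,-t)^*\chi_j$ solves the equation of Lemma~\ref{lem:scalar} with the minus sign. Every $g_k$ has zero $x$-average, so for $1\le j\le J:=\kappa^{-1/12}$,
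$$
\nu\E\la\theta,\chi_j\ra^2=\nu\sum_k\gamma_k^2\,\E\int_0^\infty\la g_k,\tilde f_j(t)\ra^2\dif t\lesssim\kappa^{1/4}(1+\nu^3j^2)\lesssim\kappa^{1/4}.
$$
The modes with $j>J$ contribute at most $J^{-2}\nu\E\|\nabla\theta\|^2$. Altogether, $\nu\E\|\theta\|^2\lesssim J\kappa^{1/4}+J^{-2}\lesssim\kappa^{1/6}$.
\end{proof}

\begin{theorem}\label{th:45}
Assume {\em(\textbf H)} and $\kappa<1$. For every stationary solution $w$ and all $\ell\in(0,1]$,
$$
\left|\frac{S_\|^\nu(\ell)}\ell+\frac45\eps\right|+\left|\frac{S_0^\nu(\ell)}\ell+\frac43\eps\right|\lesssim\ell^{1/2}+\frac{\kappa^{1/6}}{\ell^2}.
$$
\end{theorem}

\begin{proof}
Let $\varrho$ be either $\rho_\|$ or $\rho_0$. By \eqref{eq:khm3} it suffices to estimate $I_\theta-\eps$ and $I_u$, where
$$
I_\theta:=\E\la u\cdot\nabla\theta,\varrho(\ell\Lambda)\theta\ra,\qquad I_u:=\E\la u\cdot\nabla u,\varrho(\ell\Lambda)u\ra .
$$
To justify \eqref{eq:khm3} here, note that the reflected $\theta$ lies in $H^1(\T^2)\subset L^4(\T^2)$ and is not used as an advecting velocity, so the density argument applies.

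On even functions, $\Lambda^2$ acts as the Neumann Laplacian of $D$. It\^o's formula gives
$$
I_\theta=\frac12\sum_k\varrho(\ell\sqrt{\mu_k})\gamma_k^2-\nu\E\la\Lambda^2\varrho(\ell\Lambda)\theta,\theta\ra=\eps+O(\ell^2)+O\big(\ell^{-2}\nu\E\|\theta\|^2\big).
$$
The last term is controlled by Proposition~\ref{prop:theta}.

It remains to show $|I_u|\lesssim\ell^{1/2}$. Let $\omega=U'+w$, $\omega_k=\la\omega,e_k\ra$ and $n_k=\la u\cdot\nabla\omega,e_k\ra$. Since $\la u\cdot\nabla u,u\ra=0$,
$$
I_u=\sum_k\big(\varrho(\ell\sqrt{\lambda_k})-1\big)T_k,\qquad T_k:=\lambda_k^{-1}\E[\omega_kn_k].
$$
Equation \eqref{eq:w} reads $\dif w_k=-(n_k+\nu\lambda_kw_k)\dif t+\sigma_k\dif W_k$. By stationarity, $\E n_k=-\nu\lambda_k\E w_k$ and $\E[w_kn_k]=\sigma_k^2/2-\nu\lambda_k\E w_k^2$. Hence
$$
T_k=\frac{\sigma_k^2}{2\lambda_k}-\nu\E w_k^2-\vartheta\la\tau,e_k\ra\E w_k .
$$
The coefficient $\la\tau,e_k\ra$ is $O(1/j)$ for $e_k=\sqrt2\sin jy$ and vanishes for all other modes. Consequently,
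$$
|I_u|\lesssim\ell^2\big(\eta+\nu\E\|\nabla w\|^2\big)+\vartheta\|\E\bar w\|\Big(\sum_{j\ge1}j^{-2}\min\{1,\ell^4j^4\}\Big)^{1/2}\lesssim\ell^{1/2},
$$
where we used the second bound of Proposition~\ref{prop:mean}.
\end{proof}

Theorem~\ref{th:main3} follows, since $\kappa^{1/6}/\ell_D^2\to0$ when $K<1/12$.

\end{document}
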